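\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand\Hy{\mathbb{H}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\fp{\mathfrak{p}}
\newcommand\sys{{\rm sys}}
\newcommand\sysg{{\rm sysg}}
\newcommand\vol{{\rm vol}}
\newcommand\Nfr{\mathcal{N}_{fr}}
\newcommand\claim[1]{\medskip\noindent{\bf Claim #1:}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\title{Free subgroups and rank of hyperbolic $3$-manifold groups}
\author{Claude}
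\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed hyperbolic $3$-orbifold has a co-final tower of regular covers, of volumes $V_i$, whose groups are $V_i^{1/9-o(1)}$-free and have rank proportional to $V_i$. This answers a question of Belolipetsky and D\'oria. We also prove Gromov's conjecture that the free rank is at least exponential in the systole: with exponent $1/2$ for all closed hyperbolic $3$-manifolds, and with an explicit exponent for all groups acting on geodesic $\delta$-hyperbolic spaces. The three-dimensional results come from a new inequality: the isoperimetric profile of a closed hyperbolic $3$-manifold is at most $4\pi$ times the rank of its fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

All hyperbolic $3$-manifolds and orbifolds in this paper are connected and orientable. A group $\Gamma$ is \emph{$k$-free} if its $k$-generated subgroups are all free, and the largest such $k$ is the \emph{free rank} $\Nfr(\Gamma)$. We write $\rk\Gamma$ for the least number of generators of $\Gamma$. Belolipetsky and D\'oria \cite{BD} proved that a closed hyperbolic $3$-orbifold $M$ has a co-final tower of regular covers with $\Nfr(\pi_1(M_i))\ge\vol(M_i)^C$ for some $C=C(M)>0$. They asked whether $C$ can be taken independent of $M$ \cite[Question~1]{BD}. We show that any $C<1/9$ will do.

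\begin{theorem}\label{thm1}
Every closed hyperbolic $3$-orbifold $M$ has a co-final tower of regular finite-sheeted manifold covers $M_i\to M$ such that
$$\Nfr(\pi_1(M_i))\ge\frac{\vol(M_i)^{1/9}}{(\log\vol(M_i))^2}\quad\text{and}\quad \rk\pi_1(M_i)\ge c\,\vol(M_i),$$
where $c=c(M)>0$.
\end{theorem}

The second bound has the best possible order. An absolute exponent in the first was previously known for arithmetic $M$, where Belolipetsky \cite{Bel} obtained any $C<1/3$.

Let $\sys_1(M)$ be the length of a shortest closed geodesic in $M$. Gromov conjectured that for hyperbolic groups the free rank is at least exponential in the systole (see \cite[Section~5.3.A]{Gr87} and \cite[Section~2.4]{Gr09}). The papers \cite{Bel,BD} verify this along particular sequences of covers of $3$-manifolds. It holds for all closed hyperbolic $3$-manifolds:

\begin{theorem}\label{thm2}
Every closed hyperbolic $3$-manifold $M$ satisfies
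$$\Nfr(\pi_1(M))\ge\sinh^2\Big(\frac{\sys_1(M)}4\Big)-1\ge\frac14\,e^{\sys_1(M)/2}-\frac32 .$$
\end{theorem}

The main difficulty is to bound the rank of finite index subgroups from below. In \cite{Bel,BD} this is done through homology, which is why special covers are needed there. We use a geometric bound instead. Let $\Per(E)$ denote the perimeter of a set $E\subset M$, that is, the area of its boundary in the sense of De Giorgi. Let $h(M)$ be the Cheeger constant of $M$.

\begin{theorem}\label{thm3}
Let $M$ be a closed hyperbolic $3$-manifold, and suppose that a finite index subgroup of $\pi_1(M)$ is generated by $k$ elements. Then for every open set $B\subset M$ and every $0<t<\vol(B)$,
$$\inf\{\Per(E)\mid E\subset M,\ \vol(E\cap B)=t\}\le4\pi k.$$
In particular, if $r$ is the radius of any embedded ball in $M$, then
\begin{equation}\label{eq:rank}
k\ge\frac{h(M)\,\vol(M)}{8\pi}\qquad\text{and}\qquad k\ge\sinh^2\frac r2 .
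\end{equation}
\end{theorem}

With Heegaard genus in place of rank, inequalities of the form \eqref{eq:rank} are due to Lackenby \cite{La} and to Bachman, Cooper and White \cite{BCW}, respectively. White \cite{Wh} bounded the systole in terms of the rank. McMullen asked whether the radius of an embedded ball in the convex core is bounded in terms of the rank, and Biringer and Souto \cite{BS} proved this under a lower bound on the injectivity radius. Theorem~\ref{thm3} answers his question for all closed manifolds. It also shows that the rank grows linearly along congruence covers of a closed arithmetic $3$-manifold, since their Cheeger constants are bounded below (see \cite{La}). This was recorded as a conjecture in \cite{Bel}.

A different argument proves Gromov's conjecture in general.

\begin{theorem}\label{thm4}
Let a group $\Gamma$ act by isometries on a geodesic $\delta$-hyperbolic space $X$, where $\delta>0$. If
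$$d(x,\gamma x)\ge(12\log_2k+110)\,\delta\quad\text{for all }x\in X,\ \gamma\in\Gamma\setminus\{1\},$$
then $\Gamma$ is $k$-free.
\end{theorem}

Earlier results of this kind, due to Gromov \cite{Gr09}, Arzhantseva \cite{Arz}, Kapovich and Weidmann \cite{KW}, and Avramidi and Delzant \cite{AD}, require a displacement of order at least $\delta k\log k$. The bound in \cite{AD} is $100\,\delta\log_2((k+1)!)$. The order $\log k$ is optimal, because there are closed hyperbolic surfaces whose systole is logarithmic in the genus \cite{BuS}.

The covers are constructed in Section~\ref{sec2}. Theorem~\ref{thm3} is proved in Section~\ref{sec3}, Theorems~\ref{thm1} and~\ref{thm2} in Section~\ref{sec4}, and Theorem~\ref{thm4} in Section~\ref{sec5}.

We have not determined the best exponents in Theorems~\ref{thm1} and~\ref{thm2}. By Remark~\ref{rmk:sysg}, for towers with Cheeger constants bounded below the following problem now concerns only surface subgroups.

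\begin{question}
Does every closed hyperbolic $3$-manifold have a co-final tower of regular covers with $\Nfr(\pi_1(M_i))\ge\vol(M_i)^{1-o(1)}$?
\end{question}

\section{Preliminaries}\label{sec2}

Let $M$ be a closed hyperbolic $3$-manifold. As in \cite{Bel}, its \emph{systolic genus} $\sysg(M)$ is the least $g>0$ for which $\pi_1(M)$ contains the group $\Sigma$ of a closed orientable surface of genus $g$.

Given such a subgroup $\Sigma$, Thurston's construction of pleated surfaces (see \cite{CEG}) provides a free cocompact isometric action of $\Sigma$ on $\Hy^2$ and an equivariant $1$-Lipschitz map $\phi:\Hy^2\to\Hy^3$. Fix $x\in\Hy^2$ and put $d_\sigma=d(x,\sigma x)$ for $\sigma\in\Sigma$.

\begin{lemma}\label{lem:surf}
For $s>0$ and $b=2\pi(\cosh s-1)$ we have
$$\frac{b^2}{4\pi(g-1)}\le b+4\pi\cosh s\sum_{\sigma\ne1,\ d_\sigma<2s}e^{-d_\sigma/2}.$$
In particular, $\sysg(M)\ge\cosh^2(\sys_1(M)/4)$.
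\end{lemma}

\begin{proof}
Consider the function $m(y)=\#\{\sigma\mid d(y,\sigma x)<s\}$ on the surface $\Hy^2/\Sigma$, which has area $4\pi(g-1)$. The integral of $m$ is $b$. The integral of $m^2$ is the sum over $\sigma$ of the areas of $B(x,s)\cap B(\sigma x,s)$. If $y$ lies in this intersection and $z$ is the midpoint of $[x,\sigma x]$, the formula for a median gives $\cosh d(y,z)\cosh(d_\sigma/2)\le\cosh s$. So the intersection has area at most $4\pi e^{-d_\sigma/2}\cosh s$, and the inequality follows by Cauchy--Schwarz. For $s=\sys_1(M)/2$ the sum is empty, which gives the last statement.
\end{proof}

Our covers are congruence covers at primes chosen by averaging, in the spirit of the girth estimates of \cite{GHSSV}. Expanding co-final towers were first constructed in \cite{LLR}.

\begin{lemma}\label{lem:tower}
Every closed hyperbolic $3$-orbifold $M=\Hy^3/\Gamma$ has a co-final tower of regular manifold covers $M_i$, of volumes $V_i$, such that
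$$\inf_ih(M_i)>0\quad\text{and}\quad \sysg(M_i)\cdot V_i^{-1/9}(\log V_i)^2\to\infty.$$
\end{lemma}

\begin{proof}
The constants $C,c>0$ below depend only on $M$ and may change from line to line. After conjugation, the preimage $\hat\Gamma$ of $\Gamma$ in $\SL_2(\C)$ lies in $\SL_2(\cO_F[1/q_0])$ for a number field $F$ and an integer $q_0$ \cite[Chapter~3]{MR}. For each rational prime $p\nmid q_0$ that splits completely in $F$, choose a prime $\fp$ above $p$. Let $\Gamma(p)$ be the kernel of the reduction $\Gamma\to\PSL_2(\cO_F/\fp)$; its index is at most $p^3$. By Chebotarev's theorem, for large $Q$ there are at least $cQ/\log Q$ such primes in $[Q,2Q]$. Fix $o\in\Hy^3$ and write $|\gamma|=d(o,\gamma o)$.

\claim{1} An element $\gamma\ne1$ lies in $\Gamma(p)$ for at most $C(1+|\gamma|)$ primes $p$.

\medskip

By the Milnor--Schwarz lemma, the word length of $\gamma$ is $\ell\le C(1+|\gamma|)$. If $(a_{ij})$ is a matrix of $\gamma$, one of $a_{12}$, $a_{21}$, $a_{11}-a_{22}$ is non-zero. Multiplying it by a power of $q_0$ with exponent at most $C\ell$, we get an algebraic integer all of whose conjugates have modulus at most $C^\ell$. Its norm is a non-zero integer of size at most $C^\ell$, and it is divisible by each $p$ in question. This proves the claim.

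Since $\Gamma$ has finitely many conjugacy classes of torsion elements, it follows that $\Gamma(p)$ is torsion-free for large $p$.

\claim{2} For all large $Q$ there is $p\in[Q,2Q]$ with $\sysg(\Hy^3/\Gamma(p))\ge cQ^{1/3}/\log Q$.

\medskip

Define $T$ by $e^{T/2}=Q^{1/3}/\log Q$, and let $w(p)$ be the sum of $e^{-|\gamma|/2}$ over the non-trivial $\gamma\in\Gamma(p)$ with $|\gamma|\le T$. At most $Ce^{2u}$ elements of $\Gamma$ have $|\gamma|\le u$, so Claim~1 gives $\sum_pw(p)\le CTe^{3T/2}$. Hence some $p\in[Q,2Q]$ has $w(p)\le C/\log Q$.

Let $\Sigma<\Gamma(p)$ be a surface group of genus $g$, and let $D$ be the diameter of $M$. As $\Gamma(p)$ is normal, we may conjugate $\Sigma$ in $\Gamma$ so that $d(\phi(x),o)\le D$. Then $|\sigma|\le d_\sigma+2D$. For $s=T/2-D$, the sum in Lemma~\ref{lem:surf} is therefore at most $e^Dw(p)$, which tends to $0$ as $Q\to\infty$. Thus $b\le8\pi(g-1)$ for large $Q$, and the claim follows.

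\medskip

Now choose $Q_1,Q_2,\dots$ inductively, with $p_i\in[Q_i,2Q_i]$ as in Claim~2, and put $\Gamma_i=\Gamma(p_1)\cap\dots\cap\Gamma(p_i)$. We require $Q_1$ to be large, $Q_i>2Q_{i-1}$, and $\log Q_i\ge[\Gamma:\Gamma_{i-1}]$. The tower $M_i=\Hy^3/\Gamma_i$ is co-final by Claim~1. We have $V_i\le CQ_i^3\log Q_i$ and $\sysg(M_i)\ge cQ_i^{1/3}/\log Q_i$, which gives the assertion about $\sysg$.

For the Cheeger constants we use a theorem of Salehi Golsefidy and Varj\'u \cite[Theorem~1]{SGV}: if the Zariski closure of a finitely generated subgroup of $\GL_N(\Z[1/q_0])$ has perfect identity component, then the Cayley graphs of its reductions modulo square-free integers prime to $q_0$ are expanders. We apply it to $\hat\Gamma$ by restriction of scalars. The Zariski closure is a subgroup of $\SL_2(\C)^{[F:\mathbb Q]}$ that projects onto each factor, so its identity component is semisimple. The group $\Gamma/\Gamma_i$ is a quotient of the reduction modulo $p_1\cdots p_i$. Hence its Cayley graphs are expanders, which is equivalent to $\inf h(M_i)>0$ (see \cite{Br,La}).
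\end{proof}

In the next section we use the following facts about curvature bounds. For (A) see \cite{ABB}. For (B) and (C) see \cite[II.3.14, II.4.1, II.4.16]{BH} and \cite{Re}.

\begin{itemize}
\item[(A)] A hyperbolic $3$-manifold with smooth boundary is locally $\CAT(-1)$ in its path metric if at each boundary point at least one principal curvature is positive. Our sign convention is that a round ball has positive principal curvatures.
\item[(B)] The hyperbolic cone over a $\CAT(1)$ space is $\CAT(-1)$. A compact locally $\CAT(1)$ length space is $\CAT(1)$ unless it contains an isometrically embedded circle of length less than $2\pi$.
\item[(C)] The universal cover of a complete connected locally $\CAT(-1)$ length space is $\CAT(-1)$, hence contractible. A geodesic triangle in a $\CAT(-1)$ space is spanned by a $1$-Lipschitz image of its solid comparison triangle in $\Hy^2$, and this image has area less than $\pi$.
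\end{itemize}

\section{Proof of Theorem \ref{thm3}}\label{sec3}

Let $H<\pi_1(M)$ be the given subgroup. We may assume that $k=\rk H$, and then $k\ge2$. Put $\mu(E)=\vol(E\cap B)$, and let $I$ be the infimum in the theorem. Suppose for a contradiction that $I>4\pi k$. Call an open set $O\subset M$ \emph{small} if $\mu(O)<t$ and $\Per(O)<I$.

We build a presentation complex of $H$ in $M$, one geodesic triangle at a time, and show that it always lies in a small set. Each new triangle may add $2\pi$ to the perimeter. Two lemmas bring the perimeter back down. The first replaces a small set by a mean convex domain. The second finds a neighbourhood of the complex inside that domain whose perimeter is bounded in terms of $k$ alone.

We write $N_\rho(P)$ for the open $\rho$-neighbourhood of $P$, and $\cH^2$ for two-dimensional Hausdorff measure. For sets of finite perimeter we refer to \cite{Mag}. Recall that $\Per(O)\le\cH^2(\partial O)$ for open $O$.

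\begin{lemma}\label{lem:hull}
Let $P$ be a non-empty compact connected subset of a small set $O$. Then $P$ lies in the interior of a compact connected smooth domain $U\subset M$ such that $\mu(U)<t$ and $\partial U$ is non-empty and has positive mean curvature.
\end{lemma}

\begin{proof}
Choose $\lambda,\rho>0$ such that $\rho$ is less than the injectivity radius of $M$, $N_{2\rho}(P)\subset O$, and
$$\Per(O)+\lambda\,\vol(M)+4\pi\sinh^2\rho<I.$$
Take a smooth function $\psi\ge\lambda$ with $\psi=\lambda$ outside $O$ and $\psi>3\coth\rho$ on $N_\rho(P)$. By compactness, the functional
$$J(E)=\Per(E)-\int_E\psi$$
has a minimizer $E$ among the sets with $\mu(E)\le t$. From $J(E)\le J(O)$ we get $\Per(E)\le\Per(O)+\lambda\,\vol(M)$.

Let $x\in P$. The sets $E\cup B(x,s)$ with $0\le s\le\rho$ all have perimeter less than $I$, so none of them has $\mu$-measure $t$. By continuity they all have $\mu$-measure less than $t$.

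On $B_x=B(x,\rho)$ consider the radial field $\xi=(\sinh s/\sinh\rho)\,\partial_s$. It has norm at most $1$, equals the unit normal on $\partial B_x$, and satisfies $\operatorname{div}\xi\le3\coth\rho$. Therefore
$$\Per(E\cup B_x)-\Per(E)\le\Per(B_x)-\Per(E\cap B_x)\le\int_{B_x\setminus E}\operatorname{div}\xi .$$
Since $J(E)\le J(E\cup B_x)$ and $\psi>\operatorname{div}\xi$ on $B_x$, the set $B_x\setminus E$ is null.

As $\mu(E)<t$, the set $E$ minimizes $J$ under all perturbations of small volume. By the regularity theory for such minimizers in dimension three \cite{Mag,Mor}, $E$ agrees almost everywhere with a compact smooth domain whose boundary has mean curvature $\psi$. Let $U$ be the component containing $P$. It is not all of $M$, because $\mu(U)<t<\mu(M)$.
\end{proof}

We now define the complexes. Let $g_1,\dots,g_k$ generate $H$. No $g_i$ with $i\ge2$ preserves the axis of $g_1$, since otherwise $\langle g_1,g_i\rangle$ would be cyclic and $\rk H<k$. So we can choose a point $o$ on this axis such that none of the points $g_i^{\pm1}o$, $i\ge2$, lies on it.

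Each complex $K$ will have one vertex, oriented edges labelled by elements of $H$, and a map $f:K\to M$. An edge labelled $a$ is mapped to the projection of the segment $[o,ao]$, and the reversed edge is labelled $a^{-1}$. An \emph{expansion} along two oriented edges labelled $a$ and $b$ attaches a triangle whose sides are these two edges and a new edge labelled $a^{-1}b$. The triangle is mapped by the straight map to the projection of the solid geodesic triangle $[o,ao,bo]$, which may be degenerate. An expansion does not change $\pi_1(K)$.

Let $K_0$ be obtained from the rose with edges $g_1,\dots,g_k$ by the $2k-1$ expansions along the pairs
$$(g_1,g_i^{\pm1})\quad(2\le i\le k)\qquad\text{and}\qquad(g_1^{-1},g_2).$$
By the choice of $o$, these triangles are non-degenerate.

The next lemma is a form of the shrinkwrapping of Calegari and Gabai \cite{CG}, close to the $\CAT(-1)$ version of Soma \cite{So}. Its Claim~2 is the two-convexity criterion of \cite{AKP} in our setting.

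\begin{lemma}[Wrapping Lemma]\label{lem:wrap}
Let $K$ be obtained from $K_0$ by finitely many expansions. Let $U\subset M$ be a compact connected smooth domain with $f(K)\subset\inter U$, whose boundary is non-empty and has positive mean curvature. Then for each $\varepsilon>0$ there is an open set $O$ with
$$f(K)\subset O\subset U\quad\text{and}\quad\Per(O)\le(4k-2)\pi+\varepsilon.$$
\end{lemma}

\begin{proof}
Let $\hat U\to U$ be the cover corresponding to the image of $\pi_1(K)$ in $\pi_1(U)$. Its fundamental group is generated by $k$ elements. Lift $f$ to $\hat f:K\to\hat U$ and put $P=\hat f(K)$.

A degenerate triangle has its image in the union of the two edges along which it is attached. Hence $P$ is a finite union of non-degenerate immersed geodesic triangles. Near a point $x\in P$, it is the cone over a finite union $L_x$ of great circle arcs in the unit tangent sphere $S^2$.

\claim{1} Each component of each link $L_x$ contains two antipodal points.

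\medskip

The link $L_x$ is the union of the contributions of the preimages of $x$ in the non-degenerate triangles. First let $K=K_0$. An interior point of a triangle contributes a great circle. An interior point of an edge contributes one or more half circles with common endpoints. At the vertex, the corners along which the triangles were attached join the $2k$ directions of the rose into a connected set. This set contains the opposite directions of $g_1$ and $g_1^{-1}$, and every other corner has a side along the rose. So the claim holds for $K_0$.

Now add a non-degenerate triangle. Away from its corners it contributes circles and half circles. Each corner contributes an arc that meets the old link, because one of its sides runs along an old edge. So the property is preserved.

\medskip

Let $W$ be the completion of $\hat U\setminus P$ in the path metric, taken component by component. Thus $W$ is $\hat U$ cut open along $P$. Let $\partial_0W$ be the set of added points.

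\claim{2} The space $W$ is locally $\CAT(-1)$.

\medskip

Away from $\partial_0W$ this follows from (A). Near a point over $x\in P$, the space $W$ is the hyperbolic cone over the completion $D$ of a component of $S^2\setminus L_x$. This $D$ is a compact spherical surface with polygonal boundary, so it is locally $\CAT(1)$. By (B), it suffices to exclude a simple closed geodesic $c\subset D$ of length less than $2\pi$.

The image of such a curve in $S^2$ lies in the interior of a closed cap smaller than a hemisphere. Push $c$ slightly into the interior of $D$. The resulting simple curve misses $L_x$ and bounds a disc in the cap. By Claim~1, no component of $L_x$ fits in this disc, so the disc lies in $D$. It follows that $c$ bounds a disc in $D$ of area less than $2\pi$. But $c$ is a local geodesic, so all interior angles of this disc are at least $\pi$. By Gauss--Bonnet its area is at least $2\pi$, a contradiction.

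\claim{3} There is a compact set $Z\subset W$ with $\cH^2(Z)\le(4k-2)\pi$ that meets every path in $W$ from $\partial_0W$ to $\partial\hat U$.

\medskip

By (A) and (C), the compact manifold $U$ is aspherical and $\pi_1(U)$ is word hyperbolic. Since $\partial U\neq\emptyset$, Thurston's hyperbolization theorem \cite{Th} gives a complete hyperbolic metric on $\inter U$. By the tameness theorem \cite{Ag1,CG}, the cover $\inter\hat U$ is then homeomorphic to the interior of a compact manifold. Removing a collar, we obtain a compact submanifold $N\subset\inter\hat U$ with $P\subset\inter N$ and $\pi_1(N)=\pi_1(\hat U)$. Half of the rational first homology of $\partial N$ survives in $N$. So the genera of the components of $\partial N$ add up to at most $b_1(N)\le k$.

Regard $\partial N$ as a surface in $W$. The components of $W$ are aspherical by Claim~2 and (C), so the spheres in $\partial N$ are null-homotopic in $W$, and we discard them. Triangulate each component of genus $g\ge1$ with one vertex and $4g-2$ triangles. Replace the edges by geodesic loops of $W$, and span the triangles as in (C). By asphericity the new map is homotopic to the old one. We obtain a cycle homologous to $\partial N$ in $W$, whose image $Z$ has $\cH^2(Z)\le(4k-2)\pi$.

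Suppose that a path from $\partial_0W$ to $\partial\hat U$ misses $Z$. As $W\setminus Z$ is open, we may take it to be a smooth embedded arc that starts over a point where $P$ is a smooth surface, ends on $\partial\hat U$, and otherwise lies in $\inter\hat U\setminus P$. Near this arc, $W$ is a manifold with boundary in which the arc is properly embedded. So intersection with the arc defines a class in $H^2(W;\Z/2)$. This class vanishes on our cycle. It does not vanish on $\partial N$, since the arc starts inside $N$ and ends outside. This contradiction proves Claim~3.

\medskip

Let $A$ be the set of points joined to $\partial_0W$ by a path in $W\setminus Z$. It is open in $W$, misses $\partial\hat U$, and has its frontier in $Z$. Every point of $\hat U$ is joined to $\partial\hat U$ by a path of uniformly bounded length. If the point is in $A$, then by Claim~3 this path meets $P$ or $Z$. Hence $A$ is relatively compact.

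Write $\varrho$ for the distance to $P$. For small $\rho>0$ the set
$$O_\rho=(A\setminus\partial_0W)\cup N_\rho(P)\subset\inter\hat U$$
is open and relatively compact in $\hat U$. Its frontier lies in the union of $Z\cap\{\varrho>\rho\}$ and $\{\varrho=\rho\}\setminus A$. We consider only those $\rho$ with $\cH^2(Z\cap\{\varrho=\rho\})=0$, which excludes countably many values.

\claim{4} $\cH^2(\{\varrho=\rho\}\setminus A)\le\cosh^2\!\rho\cdot\cH^2(Z\cap\{\varrho<\rho\})+O(\rho)$.

\medskip

Triangulate $P$ by geodesic triangles. The points of $\{\varrho=\rho\}$ with a nearest point on an edge have total area $O(\rho)$. Any other point is the far end of a segment of length $\rho$ that is normal to an open face and realizes the distance to $P$. In $W$ these segments are pairwise disjoint, except possibly at their far ends. If the far end is not in $A\cup Z$, then the segment meets $Z\cap\{\varrho<\rho\}$.

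Slide each point along its segment to the far end. On one side of one face, this map is orthogonal projection to a plane followed by the normal push to distance $\rho$. It therefore stretches lengths by at most $\cosh\rho$, and the claim follows.

\medskip

We conclude that $\cH^2(\partial O_\rho)\le(4k-2)\pi\cosh^2\!\rho+O(\rho)$. The projection $O$ of $O_\rho$ to $U$ is open in $M$ and contains $f(K)$. Its frontier lies in the projection of $\partial O_\rho$. Taking $\rho$ small proves the lemma.
\end{proof}

We can now finish the proof. Choose a finite presentation of $H$ on the generators $g_1,\dots,g_k$. For a relator $s_1\cdots s_n$, successive expansions produce edges labelled $s_1\cdots s_j$, each homotopic to the corresponding word in the rose. The last of these edges is labelled $1$, so $f$ maps it to a point. Doing this for every relator, we get complexes $K_0\subset K_1\subset\dots\subset K_m$, each obtained from the previous one by one expansion.

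We show by induction that each $f(K_j)$ lies in a small set. In $M$, the $\rho$-neighbourhood of the image of a geodesic triangle has perimeter at most $2\pi+O(\rho)$ and volume $O(\rho)$. So a thin neighbourhood of $f(K_0)$ has perimeter at most $(4k-2)\pi+O(\rho)$, and it is small.

Suppose that $f(K_j)$ lies in a small set. Lemma~\ref{lem:hull} gives a domain $U_j$ with $\mu(U_j)<t$. Lemma~\ref{lem:wrap} then gives an open set $O_j$ with $f(K_j)\subset O_j\subset U_j$ and $\Per(O_j)\le(4k-2)\pi+\varepsilon$. Add to $O_j$ the $\rho$-neighbourhood of the next triangle. The result contains $f(K_{j+1})$, has perimeter at most $4\pi k+\varepsilon+O(\rho)$, and has $\mu$-measure at most $\mu(U_j)+O(\rho)$. Since $I>4\pi k$, it is small when $\varepsilon$ and $\rho$ are close enough to $0$.

Finally, apply Lemma~\ref{lem:hull} to $f(K_m)$ and call the resulting domain $U$. The map $\pi_1(K_m)\to\pi_1(U)$ kills all the relators, so it induces a homomorphism $H\to\pi_1(U)$. This homomorphism is injective, because its composition with $\pi_1(U)\to\pi_1(M)$ is the inclusion of $H$. By (A) and (C), $U$ is an aspherical $3$-manifold with non-empty boundary, so $\pi_1(U)$ has cohomological dimension at most $2$. But $H$ is the group of a closed aspherical $3$-manifold. This contradiction shows that $I\le4\pi k$.

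Taking $B=M$ and $t=\vol(M)/2$ gives the first inequality in \eqref{eq:rank}. For the second, let $B$ be an embedded ball of radius $r$ and let $t=\vol(B)/2$. A surface bisecting the volume of a hyperbolic ball has at least the area of an equatorial disc \cite{BCW}. Hence $4\pi k\ge2\pi(\cosh r-1)=4\pi\sinh^2(r/2)$. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}

Let $M$ be a closed hyperbolic $3$-manifold and put $k=\Nfr(\pi_1(M))+1$. Then $\pi_1(M)$ has a non-free subgroup $H$ generated by $k$ elements. If $H$ has finite index, then $k$ satisfies \eqref{eq:rank}.

If $H$ has infinite index, we use a standard argument (cf.\ \cite{BSh}). By Grushko's theorem, $H$ has a non-cyclic, freely indecomposable free factor $H_1$ of rank at most $k$. The non-compact manifold $\Hy^3/H_1$ has a compact core $N$ \cite{Sc}. After capping off spheres, $\partial N$ is non-empty, and it is incompressible by the loop theorem. Each of its components has genus at most $b_1(N)\le k$. Hence $k\ge\sysg(M)$.

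Thus in all cases
\begin{equation}\label{eq:min}
\Nfr(\pi_1(M))+1\ge\min\Big\{\sysg(M),\ \max\Big(\frac{h(M)\vol(M)}{8\pi},\ \sinh^2\frac r2\Big)\Big\},
\end{equation}
where $r$ is the radius of any embedded ball. Taking $r=\sys_1(M)/2$ and using Lemma~\ref{lem:surf}, we obtain Theorem~\ref{thm2}.

For Theorem~\ref{thm1}, take the tower of Lemma~\ref{lem:tower}. Its Cheeger constants are bounded below, so \eqref{eq:rank} gives $\rk\pi_1(M_i)\ge c\,\vol(M_i)$. Inequality \eqref{eq:min} gives the bound on the free rank for all large $i$, and we discard the earlier terms. \qed

\begin{rmk}\label{rmk:sysg}
We always have $\Nfr(\pi_1(M))<\min\{2\,\sysg(M),\rk\pi_1(M)\}$. So by \eqref{eq:min}, along covers of a fixed manifold with Cheeger constants bounded below, $\Nfr(\pi_1(M_i))$ is comparable to $\min\{\sysg(M_i),\vol(M_i)\}$.
\end{rmk}

\begin{rmk}
Ab\'ert and Nikolov \cite{AN} showed that the rank gradient of a co-final regular tower is one less than the cost of the associated profinite action. The group of a closed hyperbolic $3$-manifold is virtually fibred \cite{Ag2}, and so has cost one (cf.\ \cite{AN}). By Theorem~\ref{thm1}, no such group has fixed price. A different group without fixed price was constructed recently in \cite{OAI}.
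\end{rmk}

\section{Generalization to groups acting on hyperbolic spaces}\label{sec5}

In this section we prove Theorem~\ref{thm4}. Write
$$(x|y)_p=\tfrac12\big(d(p,x)+d(p,y)-d(x,y)\big).$$
We call $X$ \emph{$\delta$-hyperbolic} if $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$ for all $x,y,z,p$. Rescale so that $\delta=1$. We use two standard consequences of the definition \cite{Gr87}:
\begin{equation}\label{eq:hyp}
d(p,[x,y])\le(x|y)_p+2,\qquad (z_0|z_n)_p\ge\min_i(z_{i-1}|z_i)_p-\lceil\log_2n\rceil .
\end{equation}

Like the arguments in \cite{Arz,Wh}, ours starts from an almost shortest graph carrying the subgroup. The new ingredient is the following lemma. It makes a path quasiconvex with a constant that depends on its local size but not on its length.

\begin{lemma}\label{lem:chain}
Let $C=\{x_0,\dots,x_N\}\subset X$ with $d(x_{i-1},x_i)\le1$ for all $i$. Suppose that $R\ge\log_2(n+1)+6$ and that every closed ball of radius $3R+2$ contains at most $n$ points of $C$. Then
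$$d(p,C)\le(x_0|x_N)_p+R\quad\text{for all }p\in X.$$
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being clear. Applying the inductive hypothesis to initial segments of the sequence gives
\begin{equation}\label{eq:ind}
d(q,C)\le(x_0|x_i)_q+R+1\quad\text{for all }q\in X,\ 0\le i\le N.
\end{equation}
If the conclusion fails, then by \eqref{eq:hyp} some $p\in[x_0,x_N]$ has $d(p,C)>R-2$.

Let $q\in[p,x_i]$. Since $(p|x_i)_q=0$, one of $(x_0|x_i)_q$ and $(x_0|p)_q$ is at most $1$. Also $(x_0|x_N)_q\le(x_0|p)_q$, because $p\in[x_0,x_N]$. In either case \eqref{eq:ind} gives $d(q,C)\le R+2$.

If $d(p,x_i)\le2R$, put $y_i=x_i$. Otherwise let $q$ be the point of $[p,x_i]$ at distance $2R$ from $p$, and choose $y_i\in C$ within $R+2$ of $q$. In both cases
$$d(p,y_i)\le3R+2\quad\text{and}\quad(x_i|y_i)_p\ge R-2.$$
As $(x_{i-1}|x_i)_p>R-3$, we get $(y_{i-1}|y_i)_p>R-5$. The $y_i$ take at most $n$ values. After deleting loops, the sequence $x_0,y_0,\dots,y_N,x_N$ therefore has at most $n+1$ steps. Now \eqref{eq:hyp} gives
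$$0=(x_0|x_N)_p>R-5-\lceil\log_2(n+1)\rceil\ge0,$$
a contradiction.
\end{proof}

A subgroup with a bounded orbit moves an almost-centre of that orbit by at most $6$, so it is trivial. In particular $\Gamma$ is torsion-free. If the theorem fails, let $H<\Gamma$ be a non-free subgroup of least rank. We may assume that this rank is $k$, and then $k\ge2$. By Grushko's theorem $H$ is freely indecomposable, so by Stallings' theorem it has one end.

A \emph{carrier} is a connected graph $Y$ with a free $H$-action, such that $Y/H$ is finite with first Betti number at most $k$, together with an equivariant map $Y\to X$ sending edges to geodesic segments. A Cayley graph of $H$ gives an example. Distances between points of $Y$ will always be measured in $X$. The \emph{length} of a carrier is the sum of the lengths $|e|$ of the edges of $Y/H$.

Choose a carrier whose length exceeds the infimum by less than $1$. Vertices of valence one or two can be removed without increasing the length. So we may assume that $Y/H$ has at most $2k-2$ vertices and $3k-3$ edges. Put
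$$R=\lceil2\log_2k\rceil+15,\qquad S=6R+15,\qquad D=2S+5.$$
Then $R\ge\log_2(3kD)+6$, and non-trivial elements of $\Gamma$ move every point by at least $S-1$.

Call an edge \emph{long} if $|e|>D$, and subdivide each of the other edges into $D$ equal parts. A \emph{cluster} is a component of the graph obtained by deleting the interiors of the long edges. There are now fewer than $3kD$ orbits of vertices, and a ball of radius $3R+2$ contains at most one vertex from each orbit. Hence Lemma~\ref{lem:chain} applies to every edge path in a cluster.

\claim{1} Let $e$ be a long edge from $b$ to $u$, and let $b'$ be a vertex of the cluster containing $b$. Then $d(u,b')\ge|e|-1$ and $(u|b')_b\le R+1$.

\medskip

Let $z$ be any vertex of this cluster. Replace $e$, equivariantly, by an edge from $z$ to $u$. The result is again a carrier, so $d(u,z)\ge|e|-1$. Lemma~\ref{lem:chain} with $p=u$ now gives $(b|b')_u\ge|e|-1-R$. Therefore $(u|b')_b=|e|-(b|b')_u\le R+1$.

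\claim{2} Let $e$ and $e'$ be distinct oriented long edges, from $b$ to $u$ and from $b'$ to $u'$, with $b$ and $b'$ in the same cluster. Then $(u|u')_b\le S$.

\medskip

Let $x\in e$ and $x'\in e'$ be the points at distance $S$ from $b$ and $b'$. We first check that $d(x,x')\ge S-1$. If $e'$ is a translate of $e$ as an oriented edge, this follows from the displacement bound. Otherwise, since $2S<D$, the open segment $(b',x')$ is disjoint in $Y$ from all translates of $(b,x)$. Replacing $[b,x]$ equivariantly by an edge from $x'$ to $x$ then yields a carrier, and the inequality follows from the choice of $Y$.

Suppose that $(u|u')_b>S$. By Claim~1 and hyperbolicity, $(u'|b')_b\le R+2$. Using Claim~1 again,
$$\ell:=d(b,b')=(u'|b')_b+(u'|b)_{b'}\le2R+3.$$
We have $(x|u)_b=S$ and $(u'|x')_b\ge S-\ell$, so $(x|x')_b\ge S-\ell-2$ by \eqref{eq:hyp}. Hence
$$d(x,x')\le S+(S+\ell)-2(S-\ell-2)=3\ell+4<S-1,$$
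a contradiction.

\claim{3} There are no long edges.

\medskip

Suppose first that an embedded cycle in $Y$ contains long edges. List them in order as a periodic sequence $(e_i)$, with $e_i$ running from $a_i$ to $b_i$. Then $b_i$ and $a_{i+1}$ lie in the same cluster. Claims~1 and~2 give
$$(a_i|b_{i+1})_{a_{i+1}}\le S,\qquad(b_{i+1}|a_{i+2})_{a_{i+1}}\ge D-R-1>S+1.$$
By hyperbolicity $(a_i|a_{i+2})_{a_{i+1}}\le S+1$, and by Claim~1 $d(a_i,a_{i+1})>2S+4$.

We deduce by induction that $(a_0|a_{i+1})_{a_i}\le S+2$. Indeed, the previous case gives $(a_0|a_{i-1})_{a_i}>S+2$, and hyperbolicity then gives the next one. Consequently $d(a_0,a_i)$ is strictly increasing, which contradicts periodicity.

So every long edge separates $Y$. Collapsing the clusters gives a tree on which $H$ acts with trivial edge stabilizers. Since $H$ has one end, it fixes a vertex of this tree. The corresponding cluster is itself a carrier. If there were a long edge, this carrier would be shorter than $Y$ by more than $D$. This proves Claim~3.

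\medskip

Thus $Y$ is a single cluster. The orbits of $H$ are unbounded, so there are vertices $v_j,w_j$ with $d(v_j,w_j)\to\infty$. Let $p_j$ be the midpoint of $[v_j,w_j]$. By Lemma~\ref{lem:chain}, every edge path from $v_j$ to $w_j$ has a vertex within $R$ of $p_j$. After translating and passing to a subsequence, one fixed vertex $z$ is within $R$ of every $p_j$. The finitely many vertices within $2R$ of $z$ then separate $v_j$ from $w_j$, while both sequences tend to infinity in $Y$. Hence $Y$ has more than one end, and so does $H$. This contradiction proves Theorem~\ref{thm4}. \qed

\end{document}
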